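\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{conj}[Theorem]{Conjecture}
\newtheorem{lem}[Theorem]{Lemma}
\newtheorem{cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[Theorem]{Definition}
\newtheorem{ex}[Theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\DeclareMathOperator{\Imag}{Im}

\title[The BMM conjecture via straight segments]
{The BMM Symmetrising Trace Conjecture via Straight Segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the straight segments from an orbit of a complex reflection
group to a generic point form a basis of the generic Hecke algebra, and that
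the coefficient of the longest segment yields the canonical symmetrising
trace. This proves the BMM symmetrising trace conjecture for the tetrahedral
and octahedral families, and for every other complex reflection group, by one
short argument that needs neither the classification nor a computer.
\end{abstract}

\maketitle

\section{Introduction}

The Iwahori--Hecke algebra of a finite Coxeter group $W$ has a standard basis
$(T_w)_{w\in W}$, and taking the coefficient of $T_1$ makes it a symmetric
algebra. Both facts come from the length function of $W$. Brou\'e, Malle and
Rouquier \cite{BMR} defined a generic Hecke algebra $H(W)$ for every complex
reflection group $W$, as a quotient of the group algebra of its braid group.
In that generality the two facts turned into conjectures:
\begin{itemize}
\item the \emph{BMR freeness conjecture} \cite{BMR}, that $H(W)$ is free of
  rank $|W|$ over its ring of parameters;
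\item the \emph{BMM symmetrising trace conjecture} \cite{BMM}, that $H(W)$
  has a symmetrising trace which deforms the usual one on the group algebra
  and is compatible with inverting the parameters.
\end{itemize}

Both have been settled by going through the Shephard--Todd classification.
The proof of the first was completed in 2017; see \cite[Theorem 3.5]{BCCK} for
its history. As for the second, symmetrising traces for the infinite series
were constructed in \cite{BreMa,MM98}. Malle and Michel \cite{MM10} dealt with
$G_4$, $G_{12}$, $G_{22}$ and $G_{24}$, and the papers \cite{BCCK,BCC} with
$G_4,\dots,G_8$ and $G_{13}$. Chavli and Pfeiffer \cite{ChP} then proved the
conjecture for the whole tetrahedral and octahedral families
$G_4,\dots,G_{15}$. In November 2026, Chavli, Chlouveraki, Pfeiffer and
Psaromiligkos \cite{CCPP} treated all the remaining cases.

For the exceptional groups, the proofs in \cite{ChP,CCPP} start with a search
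for a suitable basis of each algebra. A computer then completes a coset table
and checks that the coefficient of $1$ has the required properties. The
purpose of this paper is to replace the search and the computations by an
elementary geometric argument.

\begin{Theorem}\label{thm:intro}
The BMM symmetrising trace conjecture holds for $G_4,\dots,G_{15}$ and, more
generally, for every complex reflection group.
\end{Theorem}

The statement is that of \cite{ChP} for $G_4,\dots,G_{15}$ and that of
\cite{CCPP} in general. What is new is the proof, in which Euclidean distance
takes over the role of the length function. Let $x$ and $y$ be generic points
of the reflection representation. The $|W|$ segments from the points of $Wx$
to $y$ avoid the reflecting hyperplanes, so they give elements of the Hecke
algebra. When $y$ moves and one of the segments sweeps across a hyperplane,
the Hecke relation says that this segment changes by a unit, up to a
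combination of \emph{shorter} segments. It follows that the segments form a
basis. When $y$ is close to $-x$, the longest segment is a half turn, and its
coefficient defines the trace. Moving $x$ shows that this form is symmetric,
comparing distances shows that it is non-degenerate, and exchanging $x$ and $y$
gives the compatibility with inversion.

The only theorem on Hecke algebras that we import is the criterion from
\cite{BMR} that a spanning set with $|W|$ elements is a basis. In particular,
we obtain the freeness conjecture along the way, and also the lifting
conjecture of Malle and Michel. Our bases are described as paths, and we do not
attempt to write them as words in the standard generators.

Some of the ideas have antecedents. Allcock and Basak \cite{AB} use geodesic
segments, and reflections that shorten them, to find generators of braid-like
groups. Honda, Krutowski, Tian and Yuan \cite{HKTY1,HKTY2} realise various
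Hecke algebras through the Morse theory of path spaces and the Floer homology
of cotangent fibres; from that viewpoint one expects a basis of geodesics and a
trace coming from Poincar\'e duality. Triangular formulas for the change of a
straight path across a wall are familiar from Picard--Lefschetz theory and the
Stokes phenomenon; see for instance \cite{GMN,KSS}. No result from these works
is used below.

\section{Preliminaries}

\subsection{Complex reflection groups}
Throughout, $W\subset\mathrm{GL}(V)$ is a finite complex reflection group. We
fix a $W$-invariant positive definite Hermitian form on $V$, with norm
$|\cdot|$. Let $\mathcal A$ be the set of reflecting hyperplanes. For
$L\in\mathcal A$, let $\alpha_L$ be a linear form with kernel $L$, and let
$r_L^\theta$ be the map that fixes $L$ pointwise and multiplies $L^\perp$ by
$\exp(i\theta)$. The pointwise stabiliser of $L$ in $W$ is cyclic, of order
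$e_L$ say, and is generated by $s_L:=r_L^{2\pi/e_L}$.

By Steinberg's theorem \cite{St}, $W$ acts freely on
$M:=V\setminus\bigcup_{L\in\mathcal A}L$. We fix $x_0\in M$. The
\emph{braid group} is $B(W):=\pi_1(M/W,Wx_0)$. We compose paths from left to
right, and use the same symbol for a path in $M$ and its image in $M/W$. A path
from $x_0$ to $wx_0$ is thus an element of $B(W)$, whose image under the
natural map $B(W)\to W$ is $w$. We write $\bpi\in B(W)$ for the full turn
$t\mapsto\exp(2\pi it)x_0$, $0\le t\le1$. For irreducible $W$, this is the
element $\mathbf z^{|Z(W)|}$ of \cite{ChP}.

Let $U$ be an open ball that is centred at a point of $L\in\mathcal A$ and
meets no other hyperplane of $\mathcal A$, and let $q\in U\setminus L$. The arc
\[
\rho_{L,q}\colon t\mapsto r_L^{2\pi t/e_L}q,\qquad 0\le t\le 1,
\]
joins $q$ to $s_Lq$, so it is a loop in $M/W$. The \emph{braided reflections}
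around $L$ are the elements $\beta\rho_{L,q}\beta^{-1}$, where $\beta$ is a
path from $x_0$ to $q$.

\subsection{Hecke algebras}
Let $R:=\mathbb Z[u_{L,j}^{\pm1}]$, where $L\in\mathcal A$, $1\le j\le e_L$,
and $u_{wL,j}=u_{L,j}$ for $w\in W$. The \emph{generic Hecke algebra} $H(W)$ is
the quotient of $R[B(W)]$ by the relations $\prod_j(\mathbf s-u_{L,j})=0$, for
all $L$ and all braided reflections $\mathbf s$ around $L$. The image of
$b\in B(W)$ in $H(W)$ is denoted by $T_b$.

It is convenient to let the end points vary. For $x,y\in M$, let $H(x,y)$ be
the free $R$-module on the homotopy classes of paths in $M/W$ from $Wx$ to
$Wy$, divided by the span of all the elements
\[
\beta\,\prod_{j=1}^{e_L}(\rho_{L,q}-u_{L,j})\,\beta',
\]
where $\beta$ runs from $Wx$ to $Wq$ and $\beta'$ from $Wq$ to $Wy$. This
module depends only on the orbits of $x$ and $y$, and $H(x_0,x_0)=H(W)$.
Concatenation gives associative products $H(x,y)\times H(y,z)\to H(x,z)$ for
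which every path is invertible. Hence every $H(x,y)$ is isomorphic to $H(W)$ as
an $R$-module.

For $\rho=\rho_{L,q}$ and $e=e_L$, the Hecke relation in $H(q,q)$ has the form
\begin{equation}\label{eq:hecke}
\rho^e=c_0+c_1\rho+\dots+c_{e-1}\rho^{e-1},\qquad c_k\in R,\quad
c_0\in R^\times.
\end{equation}
Multiplying by $c_0^{-1}\rho^{-e}$ shows that $\rho^{-1}$ satisfies a relation
of the same form.

Let $c\mapsto c^*$ be the automorphism of $R$ that inverts each $u_{L,j}$.
Since $\prod_j(\rho^{-1}-u_{L,j}^{-1})$ is $\prod_j(\rho-u_{L,j})$ times an
invertible element, there are well-defined bijections
\begin{equation}\label{eq:iota}
\iota\colon H(x,y)\to H(y,x),\qquad
\sum_\beta c_\beta\,\beta\mapsto\sum_\beta c_\beta^*\,\beta^{-1},
\end{equation}
and they reverse the order of products.

\subsection{The conjectures}
A \emph{symmetrising trace} on a free $R$-algebra of finite rank is a linear
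form $\tau$ such that $\tau(hh')=\tau(h'h)$ for all $h,h'$, and such that the
Gram matrix of $(h,h')\mapsto\tau(hh')$ in a basis has determinant in
$R^\times$. The following is \cite[\S2.1]{BMM}, in the form given in
\cite{ChP}.

\begin{conj}[The BMM symmetrising trace conjecture]\label{conj:BMM}
There is a linear form $\tau\colon H(W)\to R$ with the following properties.
\begin{enumerate}
\item It is a symmetrising trace.
\item Under the specialisation $u_{L,j}\mapsto\exp(2\pi ij/e_L)$, which turns
  $H(W)$ into the group algebra of $W$, it becomes the form
  $w\mapsto\delta_{1,w}$.
\item For every $b\in B(W)$, we have
  $\tau(T_{b^{-1}})^*=\tau(T_{b\bpi})/\tau(T_{\bpi})$.
\end{enumerate}
\end{conj}

When $H(W)$ is free, there is at most one such form \cite[\S2.1]{BMM}. The
\emph{lifting conjecture} \cite[Conjecture 2.6]{MM10} asks in addition for
lifts $\mathbf w\in B(W)$ of the elements $w\in W$, with $\mathbf 1=1$, such
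that $\tau(T_{\mathbf w})=\delta_{1,w}$.

We shall use the following standard result; see
\cite[proof of Theorem 4.24]{BMR} or \cite[Proposition 2.4(1)]{Mar}.

\begin{Proposition}\label{prop:span}
If $|W|$ elements span $H(W)$ as an $R$-module, then they form a basis.
\end{Proposition}

It holds because the monodromy of the Knizhnik--Zamolodchikov connection
deforms the regular representation of $W$ to all nearby values of the
parameters. It is also an immediate consequence of the freeness theorem, which
is assumed in \cite{ChP}.

\section{Proof of the BMM symmetrising trace conjecture}

We first study how a segment changes when its end point moves, and deduce that
segments give bases. We then define the trace, prove that it is symmetric and
non-degenerate, and check Conditions (2) and (3).

\subsection{Straight segments}
We write $[x,y]$ for the segment from $x$ to $y$ and, if it lies in $M$, also
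for its class in $H(x,y)$. As classes, $[wx,wy]=[x,y]$ for $w\in W$, and
$[y,x]=[x,y]^{-1}$. If the solid triangle with vertices $x,y,z$ lies in $M$,
then $[x,y][y,z]=[x,z]$. This applies, in particular, when $[x,y]\subset M$ and
$z$ is close to $y$.

\begin{defi}
A pair $(x,y)\in M\times M$ is \emph{generic} if
$\alpha_L(y)/\alpha_L(wx)\notin\mathbb R$ for all $L\in\mathcal A$ and
$w\in W$, and if the $|W|$ distances $|wx-y|$ are pairwise distinct.
\end{defi}

This condition is open, symmetric in $x$ and $y$, and depends only on the
orbits $Wx$ and $Wy$. It implies that all the segments $[wx,y]$ lie in $M$.

Until the end of Section~\ref{sec:bases} we fix $x\in M$, and we call $y$
\emph{generic} if $(x,y)$ is. The generic points are those that lie on none of
the finitely many real linear hyperplanes
\[
\{v\in V:\alpha_L(v)/\alpha_L(a)\in\mathbb R\},\qquad
\{v\in V:|a-v|=|b-v|\},
\]
where $L\in\mathcal A$ and $a\ne b$ are in $Wx$. We call these hyperplanes
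\emph{walls}. Two generic points $y,y'$ are \emph{adjacent} if $[y,y']$ lies in
$M$ and meets at most one wall. For $a\in Wx$ and generic $y$, we set
\[
D_a(y):=\{b\in Wx:|b-y|<|a-y|\},\qquad
F_a(y):=\sum_{b\in D_a(y)}R\,[b,y]\subseteq H(x,y).
\]
Thus $F_a(y)$ is spanned by the segments that are shorter than $[a,y]$.

\begin{lem}\label{lem:cut}
Let $y,y'$ be generic, with $[y,y']\subset M$. There are points
$y=y_0,y_1,\dots,y_m=y'$, each adjacent to the next, such that
$[y,y']=[y_0,y_1]\cdots[y_{m-1},y_m]$ and such that
$D_a(y_0)\subseteq\dots\subseteq D_a(y_m)$ whenever
$D_a(y)\subseteq D_a(y')$.
\end{lem}

\begin{proof}
Two distinct walls intersect in real codimension $2$. So we can choose $y''$
such that $[y,y'']$ avoids all these intersections, and so close to $y'$ that
$[y'',y']$ meets no wall and $[y,y']=[y,y''][y'',y']$. Cut $[y,y'']$ between
its successive crossings with walls, and append $[y'',y']$. We have
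$D_a(y'')=D_a(y')$, and each condition $|b-v|<|a-v|$ confines $v$ to a
half-space. So if $D_a(y)\subseteq D_a(y')$, then a point moving from $y$ to
$y''$ may enter these half-spaces but leaves none of them.
\end{proof}

The next lemma is the only computation with the Hecke relation that we need.

\begin{lem}\label{lem:cross}
Let $y,y'$ be adjacent and let $a\in Wx$. There is a generic point $q$ such
that $[q,y']\subset M$, $D_a(q)\subseteq D_a(y')$ and
\[
[a,y][y,y']\in R^\times[a,y']+F_a(q)\,[q,y'].
\]
\end{lem}

\begin{proof}
Let $\Delta$ be the solid triangle with vertices $a,y,y'$. If
$\Delta\subset M$, take $q=y'$. Otherwise there is $v\in[y,y']$ such that
$[a,v]$ meets some $L\in\mathcal A$, at an interior point $p$. Put
$\alpha:=\alpha_L/\alpha_L(a)$, $e:=e_L$ and $s:=s_L$. Then $\alpha(v)$ is a
negative real number, so the unique wall that meets $[y,y']$ is
$P:=\{\Imag\alpha=0\}$. Since $P$ determines $L=P\cap iP$, the triangle
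$\Delta$ meets no other hyperplane of $\mathcal A$. Choose an open convex set
$N\supset\Delta$ with the same property, and an open ball $U\subset N$ centred
at $p$.

Call the total variation of $\arg\alpha$ along a path in $N\setminus L$,
counted with sign, its \emph{angle}. Two such paths with the same end points
and the same angle are homotopic in $N\setminus L\subset M$. Indeed,
homotheties with centre $p$ shrink any loop of $N\setminus L$ into
$U\setminus L$ without changing its angle, and $\arg\alpha$ is a homotopy
equivalence from $U\setminus L$ to the circle.

The points $y$ and $y'$ lie on opposite sides of $P$. We assume that
$\Imag\alpha(y')<0$, as in Figure~\ref{fig:cross}. In the other case, change
the signs of all angles below, and replace $s$ and $\rho$ by their inverses.

\smallskip\noindent\textbf{Choice of $q$.}
Pick $q_0\in U$ strictly between $p$ and $v$, so that $\alpha(q_0)<0$. Then
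pick a generic point $q\in U$ with
\[
\arg\alpha(q)=-\pi+\delta,\qquad 0<\delta<\pi/e,
\]
so close to $q_0$ that $|b-q_0|\le|a-q_0|$ for all $b\in D_a(q)$. The segment
$[q,y']$ lies in $N\cap\{\Imag\alpha<0\}$, hence in $M$. For $b\in D_a(q)$ we
have
\[
|b-v|\le|b-q_0|+|q_0-v|\le|a-q_0|+|q_0-v|=|a-v|.
\]
The bisector of $a$ and $b$ is a wall that does not contain $a$. It therefore
differs from $P$ and does not meet $[y,y']$. Hence $b\in D_a(y')$, and we have
shown that $D_a(q)\subseteq D_a(y')$.

\smallskip\noindent\textbf{The Hecke relation.}
Let $\rho:=\rho_{L,q}$. For $0\le k<e$, the path $[a,q]\rho^k$ runs from $a$ to
$s^kq$ and has angle $\theta_k:=-\pi+\delta+2\pi k/e$. As $|\theta_k|<\pi$,
this is also the angle of the segment $[a,s^kq]$. Thus
\[
[a,q]\rho^k=[a,s^kq]=[s^{-k}a,q]\qquad(0\le k<e).
\]
If $0<k<e$, then $|\theta_k|<\pi-\delta=|\theta_0|$. Since $s^kq$ is obtained
from $q$ by a rotation around $L$, it follows that $|a-s^kq|<|a-q|$, that is,
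$s^{-k}a\in D_a(q)$.

Finally, let $\phi\in(-\pi,0)$ be the argument of $\alpha(y')$. The paths
$[a,y']$ and $[a,q][q,y']$ both have angle $\phi$. The paths $[a,y][y,y']$ and
$[a,q]\rho^e[q,y']$ both have angle $\phi+2\pi$. So \eqref{eq:hecke} gives
\[
[a,y][y,y']=[a,q]\rho^e[q,y']
=c_0\,[a,y']+\sum_{k=1}^{e-1}c_k\,[s^{-k}a,q][q,y'].\qedhere
\]
\end{proof}

\begin{figure}[htb]
\begin{center}
\begin{tikzpicture}[scale=1.05]
\coordinate (a) at (4,0);
\coordinate (y) at (-4,1.3);
\coordinate (yy) at (-4,-1.3);
\coordinate (q) at (-170:1.5);
\coordinate (q1) at (-50:1.5);
\coordinate (q2) at (70:1.5);
\draw[dotted] (0,0) circle (1.5);
\draw[gray] (-4,0) -- (0,0);
\draw[thick] (a) -- (y) -- (yy) -- cycle;
\draw[dashed] (a) -- (q) -- (yy);
\draw[dashed] (a) -- (q1);
\draw[dashed] (a) -- (q2);
\foreach \z in {a,y,yy,q,q1,q2} \fill (\z) circle (1.5pt);
\fill (-4,0) circle (1.5pt) node[left] {$v$};
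\draw[fill=white] (0,0) circle (2pt) node[above] {$L$};
\node[right] at (a) {$a$};
\node[left] at (y) {$y$};
\node[left] at (yy) {$y'$};
\node[below right] at (q) {$q$};
\node[below right] at (q1) {$sq$};
\node[above] at (q2) {$s^2q$};
\end{tikzpicture}
\end{center}
\caption{The image under $\alpha$ of the paths in Lemma~\ref{lem:cross}, for
$e=3$.}
\label{fig:cross}
\end{figure}

\subsection{Bases of segments}\label{sec:bases}
The error term in Lemma~\ref{lem:cross} consists of broken paths. We
straighten them by induction on the number of shorter segments.

\begin{Proposition}\label{prop:transport}
Let $a\in Wx$, and let $y,y'$ be generic, with $[y,y']\subset M$ and
$D_a(y)\subseteq D_a(y')$. Then $F_a(y)\,[y,y']\subseteq F_a(y')$.
\end{Proposition}

\begin{proof}
We argue by induction on $|D_a(y')|$, for all triples $(a,y,y')$ at once. There
is nothing to prove if this number is $0$. Cutting the segment as in
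Lemma~\ref{lem:cut} does not increase it, so we may assume that $y$ and $y'$
are adjacent. Let $b\in D_a(y)$. Then $b\in D_a(y')$, and so
$D_b(y')\subsetneq D_a(y')$. Lemma~\ref{lem:cross}, applied to $b$, provides a
generic $q$ with $[q,y']\subset M$, $D_b(q)\subseteq D_b(y')$ and
\[
[b,y][y,y']\in R\,[b,y']+F_b(q)\,[q,y'].
\]
By the induction hypothesis for $(b,q,y')$, the last summand lies in
$F_b(y')$. Both $[b,y']$ and $F_b(y')$ lie in $F_a(y')$.
\end{proof}

\begin{cor}\label{cor:triangular}
Let $a\in Wx$, and let $y,y'$ be generic, with $[y,y']\subset M$. If $y$ and
$y'$ are adjacent, or if $D_a(y)\subseteq D_a(y')$, then
\[
[a,y][y,y']\in R^\times[a,y']+F_a(y').
\]
\end{cor}

\begin{proof}
In the first case, combine Lemma~\ref{lem:cross} with
Proposition~\ref{prop:transport} for $(a,q,y')$. In the second, cut the segment
as in Lemma~\ref{lem:cut}, and apply the first case and
Proposition~\ref{prop:transport} to each piece.
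\end{proof}

\begin{Proposition}\label{prop:basis}
For generic $y$, the segments $[a,y]$, $a\in Wx$, form an $R$-basis of
$H(x,y)$. In particular, $H(W)$ is free of rank $|W|$.
\end{Proposition}

\begin{proof}
Let $S(y)$ be the span of these segments. By Corollary~\ref{cor:triangular}, we
have $S(y)[y,y']\subseteq S(y')$ if $y$ and $y'$ are adjacent. Any path $\beta$
in $M$ between generic points $y$ and $y'$ is homotopic to a polygonal path
with generic vertices. So Lemma~\ref{lem:cut} gives
$S(y)\beta\subseteq S(y')$.

Now $H(x,y)$ is spanned by the paths $\beta$ in $M$ from a point $a\in Wx$ to
$y$. For such a path, $[y,a]\beta$ is a loop at $y$, and therefore
$\beta=[a,y]\cdot[y,a]\beta\in S(y)$. Hence $S(y)=H(x,y)$, and
Proposition~\ref{prop:span} applies.
\end{proof}

\subsection{The trace}
We now let $x\in M$ vary, and consider the set
\[
C_x:=\{y\in V:|wx-y|<|x-y|\text{ for all }w\in W\setminus\{1\}\}.
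\]
It is an intersection of open half-spaces and contains $-x$. It lies in $M$,
because $|s_Lx-y|=|x-y|$ for $y\in L$. For $x,y\in M$, the conditions
$y\in C_x$ and $x\in C_y$ are equivalent. We call $(x,y)$ an \emph{opposite
pair} if it is generic and $y\in C_x$. This condition is open and symmetric.
For an opposite pair we set
\[
F(x,y):=\sum_{w\ne1}R\,[wx,y]=F_x(y),\qquad
\gamma_{x,y}:=\kappa_x\,[-x,y],
\]
where $\kappa_x$ is the half turn $t\mapsto\exp(-\pi it)x$, $0\le t\le1$.

\begin{lem}\label{lem:def}
Let $x\in M$.
\begin{enumerate}
\item There is an opposite pair $(x,y)$ with $\gamma_{x,y}=[x,y]$.
\item For every opposite pair $(x,y)$, the quotient $H(x,y)/F(x,y)$ is free of
  rank one, with basis $\gamma_{x,y}$.
\item The linear form $\tau_x\colon H(x,x)\to R$ defined by
  \begin{equation}\label{eq:tau}
  h\,\gamma_{x,y}\equiv\tau_x(h)\,\gamma_{x,y}\pmod{F(x,y)}
  \end{equation}
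  does not depend on $y$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $\varepsilon>0$, the point $z:=\exp(-i(\pi-\varepsilon))x$ lies in
$C_x$. The paths $[x,z]$ and $\kappa_x[-x,z]$ lie in the punctured line
$\C^\times x\subset M$, and both turn through the angle $-\pi+\varepsilon$. So
they are homotopic. The same is then true with $z$ replaced by any generic
point $y$ close to $z$, which proves (1). For this $y$, assertion (2) follows
from Proposition~\ref{prop:basis}.

Let $(x,y)$ and $(x,y')$ be any two opposite pairs. Since $C_x$ is convex and
contained in $M$, we have $[y,y']\subset M$ and
$\gamma_{x,y}[y,y']=\gamma_{x,y'}$. Moreover
$D_x(y)=D_x(y')=Wx\setminus\{x\}$, so Proposition~\ref{prop:transport}, applied
in both directions, gives $F(x,y)[y,y']=F(x,y')$. This proves (2) in general,
and (3).
\end{proof}

We set $\tau:=\tau_{x_0}$. Its symmetry expresses the fact that the
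construction is continuous in $x$.

\begin{Proposition}\label{prop:trace}
For every path $\beta$ in $M/W$ from $Wx$ to $Wx'$ and every $h\in H(x,x)$, we
have
\begin{equation}\label{eq:invariance}
\tau_{x'}(\beta^{-1}h\beta)=\tau_x(h).
\end{equation}
In particular, $\tau(hh')=\tau(h'h)$ for all $h,h'\in H(W)$.
\end{Proposition}

\begin{proof}
For $w\in W$ we have $F(wx,wy)=F(x,y)$ and $\gamma_{wx,wy}=\gamma_{x,y}$, so
that $\tau_{wx}=\tau_x$. It therefore suffices to consider paths in $M$ from
$x$ to $x'$.

Fix an opposite pair $(x,y)$. Let $x'$ lie in a sufficiently small ball around
$x$, and let $\beta=[x,x']=[wx,wx']$. Then $(x',y)$ is an opposite pair,
$\beta\,[wx',y]=[wx,y]$ for all $w$, and $\beta\gamma_{x',y}=\gamma_{x,y}$.
Hence $\beta F(x',y)=F(x,y)$, and multiplying \eqref{eq:tau} on the left by
$\beta^{-1}$ gives \eqref{eq:invariance}. The paths that satisfy
\eqref{eq:invariance} are closed under products and inverses. So they include
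all paths inside these small balls and, by compactness, all paths in $M$.

Taking $x=x'=x_0$, we see that $\tau$ is invariant under conjugation by the
elements $T_b$, $b\in B(W)$. These elements span $H(W)$.
\end{proof}

\subsection{The Gram matrix}
In place of computing a determinant, we exhibit two families of elements whose
pairing is triangular.

\begin{Proposition}\label{prop:gram}
The form $\tau$ is a symmetrising trace.
\end{Proposition}

\begin{proof}
Put $x=x_0$ and $n=|W|$. Choose $y$ as in Lemma~\ref{lem:def}(1), and choose
$v\in M$ such that $(x,v)$ and $(v,y)$ are both generic. List the elements
$w_1,\dots,w_n$ of $W$ so that $|w_1x-v|<\dots<|w_nx-v|$, and define elements
of $H(W)$ by
\[
f_j:=[w_jx,v][v,x],\qquad g_k:=[x,v][v,w_ky][y,x]\qquad(1\le j,k\le n).
\]
The $f_j$ form a basis, by Proposition~\ref{prop:basis}. By \eqref{eq:tau},
$\tau(f_jg_k)$ is the coefficient of $[x,y]$ in $[w_jx,v][v,w_ky]$, modulo
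$F(x,y)$.

Fix $k$, and put $a=w_kx$ and $y'=w_ky$. Then
$D_a(y')=Wx\setminus\{a\}$ contains $D_a(v)$, and we have $F_a(y')=F(x,y)$ and
$[a,y']=[x,y]$. If $j<k$, then $w_jx\in D_a(v)$, so $\tau(f_jg_k)=0$ by
Proposition~\ref{prop:transport}. If $j=k$, then $\tau(f_jg_k)\in R^\times$ by
Corollary~\ref{cor:triangular}.

The matrix $(\tau(f_jg_k))$ is thus triangular with units on the diagonal. It
equals $AQ$, where $A=(\tau(f_jf_k))$ is the Gram matrix and $Q$ is the matrix
over $R$ that expresses the $g_k$ in the basis $(f_j)$. Hence
$\det A\in R^\times$. Symmetry was proved in Proposition~\ref{prop:trace}.
\end{proof}

\subsection{Conclusion}
It remains to verify Conditions (2) and (3) of Conjecture~\ref{conj:BMM}. We
keep $x=x_0$ and the point $y$ of Lemma~\ref{lem:def}(1), and we write
$\gamma:=\gamma_{x,y}=[x,y]$.

\smallskip\noindent\textbf{Condition (2).}
For $w\in W$, let
\begin{equation}\label{eq:lift}
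\mathbf w:=[x,wy][wy,wx]\in B(W).
\end{equation}
This is a lift of $w$, with $\mathbf 1=1$, and
$T_{\mathbf w}\gamma=[w^{-1}x,y]$. By Proposition~\ref{prop:basis}, the
$T_{\mathbf w}$ form a basis of $H(W)$, and by \eqref{eq:tau} we have
$\tau(T_{\mathbf w})=\delta_{1,w}$. Since $T_{\mathbf w}$ specialises to $w$,
Condition (2) holds.

\smallskip\noindent\textbf{Condition (3).}
The pair $(y,x)$ is also opposite; put $\gamma':=\gamma_{y,x}$. Rotating the
segment $[-x,y]$ through a half turn shows that
$[-x,y]\kappa_y=\kappa_{-x}[x,-y]$. Hence
\[
\gamma\gamma'=\kappa_x[-x,y]\,\kappa_y[-y,x]=\kappa_x\kappa_{-x}=\bpi^{-1},
\qquad\text{so that}\qquad\gamma^{-1}=\gamma'\bpi.
\]
The map $\iota$ of \eqref{eq:iota} sends $[wx,y]$ to $[y,wx]=[w^{-1}y,x]$, so
it sends $F(x,y)$ onto $F(y,x)$. Let $b\in B(W)$. Applying $\iota$ to
\eqref{eq:tau} with $h=T_{b^{-1}}$, we obtain
\begin{equation}\label{eq:dual}
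\gamma'\,T_{\bpi b}\equiv\tau(T_{b^{-1}})^*\,\gamma'\,T_{\bpi}\pmod{F(y,x)}.
\end{equation}
On the other hand, for any $h\in H(W)$, the definition of $\tau_y$ and
\eqref{eq:invariance} give
\[
\gamma'h=(\gamma'h\gamma'^{-1})\,\gamma'
\equiv\tau_y(\gamma'h\gamma'^{-1})\,\gamma'=\tau(h)\,\gamma'\pmod{F(y,x)}.
\]
As $\gamma'$ is a basis of $H(y,x)/F(y,x)$, the congruence \eqref{eq:dual}
becomes
\[
\tau(T_{b\bpi})=\tau(T_{\bpi b})=\tau(T_{b^{-1}})^*\,\tau(T_{\bpi}).
\]
The case $b=\bpi^{-1}$ shows that $\tau(T_{\bpi})$ is a unit, and Condition (3)
follows.

\begin{ex}
Let $W$ be cyclic of order $e$, acting on $V=\C$, and let $\mathbf s$ be its
braided reflection. Take $x=1$ and $y=\exp(-i(\pi-\varepsilon))$ with
$\varepsilon>0$ small. For $w=\exp(2\pi ik/e)$ with $0\le k<e$, the two
segments in \eqref{eq:lift} turn through $-\pi+\varepsilon+2\pi k/e$ and
$\pi-\varepsilon$. So $\mathbf w=\mathbf s^k$, and $\tau$ is the coefficient of
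$1$ in the basis $1,T_{\mathbf s},\dots,T_{\mathbf s}^{e-1}$.
\end{ex}

Together with Proposition~\ref{prop:gram}, which is Condition (1), we have
proved the following theorem. It contains Theorem~\ref{thm:intro}.

\begin{Theorem}
Let $W$ be a complex reflection group. The lifts \eqref{eq:lift} give an
$R$-basis $(T_{\mathbf w})_{w\in W}$ of $H(W)$, and the linear form
$\tau(T_{\mathbf w})=\delta_{1,w}$ satisfies Conditions \textup{(1)},
\textup{(2)} and \textup{(3)} of Conjecture~\ref{conj:BMM}. Thus the BMM
symmetrising trace conjecture and the lifting conjecture hold for $W$.
\end{Theorem}

\end{document}
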